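\documentclass[11pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\def\CC{{\mathbb C}}
\def\FF{{\mathbb F}}
\def\NN{{\mathbb N}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\cE{{\mathcal E}}
\def\cB{{\mathcal B}}
\def\s{\sigma}
\def\l{\lambda}
\def\ad{\operatorname{ad}}
\def\Br{\operatorname{Br}}
\def\gr{\operatorname{gr}}
\def\hgt{\operatorname{ht}}
\def\PSL{\operatorname{PSL}}

\title{The growth of the Fomin--Kirillov algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Fomin--Kirillov algebra $\cE_n$ is a quadratic algebra with one generator for each transposition in the symmetric group $S_n$. It has finite dimension when $n\le 5$, and Fomin and Kirillov asked what happens for larger $n$. We prove that $\cE_n$ has infinite dimension, and infinite Gelfand--Kirillov dimension, for all $n\ge 6$ and over every field. When $n\ge 7$ it has exponential growth, so is not noetherian.

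The same bounds hold for the associated complex Nichols algebras. Consequently, when $n\ge6$ the only finite-dimensional complex pointed Hopf algebra with group $S_n$ is the group algebra. We also settle the remaining case over $S_5$. The proofs reduce modulo 2 and then discard everything on which an involution acts freely.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{}
The algebra $\cE_n$ is generated over a field by degree-one elements $x_{ij}=-x_{ji}$, $1\le i\ne j\le n$, subject to the relations
\begin{equation}\label{FK.relns}
x_{ij}^2=0,\qquad x_{ij}x_{kl}=x_{kl}x_{ij},\qquad x_{ij}x_{jk}+x_{jk}x_{ki}+x_{ki}x_{ij}=0,
\end{equation}
where $i,j,k,l$ are distinct. Fomin and Kirillov introduced it as a model for Schubert calculus \cite{FK}. For $n=3,4,5$ its dimension is $12$, $576$, and $8294400$, and they asked whether it is always finite-dimensional \cite[\S2]{FK}.

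Over $\CC$, the algebra $\cE_n$ maps onto a Nichols algebra \cite{MS}. The question is therefore part of the classification of finite-dimensional pointed Hopf algebras, where it has been a long-standing obstacle.

\subsection{Results about $\cE_n$}
Theorem \ref{thm.FK} shows that, over every field,
\begin{enumerate}
\item if $n\ge6$, then $\dim(\cE_n)_{\le d}\ge e^{\kappa\sqrt d}$ for some $\kappa>0$ and all $d$, so $\cE_n$ has infinite dimension and infinite Gelfand--Kirillov dimension;
\item if $n\ge7$, then $\cE_n$ has exponential growth and is neither left nor right noetherian.
\end{enumerate}

\subsection{Results about pointed Hopf algebras}
Andruskiewitsch, Fantino, Gra\~na, and Vendramin showed that, for $n\ge5$, a simple Yetter--Drinfeld module over $S_n$ has an infinite-dimensional Nichols algebra unless it belongs to a short list \cite[Thm.~1.1]{AFGV}. Up to automorphisms of $S_n$, the undecided cases were the transpositions for $n\ge6$ and the class of $(12)(345)$ in $S_5$. Theorem \ref{thm.pointed} decides all of them. Over $\CC$,
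\begin{enumerate}
\item if $n\ge6$, every finite-dimensional pointed Hopf algebra with group $S_n$ is the group algebra;
\item if $n=5$, the two known finite-dimensional Nichols algebras are the only ones.
\end{enumerate}
The argument for $S_5$ also applies to semisimple classes in $\PSL_2(q)$ (Corollary \ref{cor.psl}).

\subsection{Earlier work}
Blasiak, Liu, and M\'esz\'aros studied the subalgebras of $\cE_n$ attached to graphs \cite{BLM}, and B\"arligea studied what finite dimension would imply for integrals in the Nichols algebra \cite{Ba}. There are classification theorems for finite-dimensional Nichols algebras of non-simple semisimple modules \cite{HV}, of simple modules of prime dimension \cite{HMV}, and over solvable groups \cite{AHV}. None of these decides the case of transpositions, and we know of no earlier proof that any $\cE_n$ is infinite-dimensional.

\subsection{Relations and the graph of a bijection}
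Chirvasitu and Smith \cite{CS} recover the relations of certain quadratic algebras from the graph of a bijection between two finite sets, and they organize those sets into the fixed points and the free orbits of a group of involutions.

Modulo 2, the relations \eqref{FK.relns} have a similar description. Let $X$ be the set of transpositions. The relations span the space of functions on $X\times X$ that are invariant under the bijection $(g,h)\mapsto(ghg^{-1},g)$. We let the involution $(12)(34)$ act on this configuration, and on the algebra it determines. In characteristic 2 the free part can be thrown away without losing either the product or the coproduct. What is left contains modules over the dihedral group of order 8, arranged in a star with $n-2$ arms. That star is an affine Dynkin diagram when $n=6$, and is of indefinite type when $n\ge7$.

\subsection{Sources of the methods}
No theorem in \cite{CS} is needed here. The operation that discards the free part is the classical Brauer, or Tate, construction; for its monoidal properties see \cite{EO,Tr}. Our use of it resembles Lusztig's folding of quantum groups \cite{Lu} and its modular version due to Shoji and Zhou \cite{ShZ}. Lentner and Lochmann observed that graded traces of group elements on Nichols algebras factor much as Hilbert series do \cite{LL}.

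Reducing a Nichols algebra modulo a prime and then filtering by the powers of a Hopf ideal is an idea of Heckenberger, Meir, and Vendramin \cite{HMV}. Lemma \ref{lem.prim}(1) is standard, and Lemma \ref{lem.prim}(2) is a variant of a device in \cite{AAH}. The modules in Section \ref{sect.dihedral} appear, for diagrams of finite type, in \cite{MS,HV}. The one deep result used in the proof of the growth estimates is the reflection theory of \cite{AHS,HS20}.

\subsection{Some questions}
We prove no upper bounds. Does $\cE_6$ have subexponential growth, as the affine diagram suggests? Is it noetherian? Our results on $\cE_n$ hold in every characteristic, but we do not know whether its Nichols quotient is infinite-dimensional in every odd characteristic.

\section{Lower bounds for Hilbert series}

\subsection{Notation}
Throughout, $\Bbbk$ denotes an algebraic closure of $\FF_2$ and $G$ is a finite group. For the basic facts in this subsection, which hold over any field, see \cite{AS,HS20}.

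\subsubsection{}
A Yetter--Drinfeld module over $G$ is a $G$-module $V=\bigoplus_{g\in G}V_g$ such that $hV_g=V_{hgh^{-1}}$. We say that the elements of $V_g$ have {\sf color} $g$, and keep the word ``degree'' for other gradings. The braiding is
$$
c(v\otimes w)=gw\otimes v\qquad\text{for $v$ of color $g$.}
$$
If $\rho$ is a representation of the centralizer of $x\in G$, then $M(x,\rho)$ denotes the induced module, with $\rho$ placed in color $x$. If $X$ is the conjugacy class of $x$, we write $\Bbbk X$ for the module over $\Bbbk$ obtained from the trivial character. It is the permutation module with basis $X$.

\subsubsection{}
A {\sf bialgebra over $G$} will mean a connected, locally finite, $\NN$-graded bialgebra $H$ in the category of Yetter--Drinfeld modules. Thus $\Delta$ is multiplicative for the product
$$
(u\otimes v)(u'\otimes v')=u(gu')\otimes vv'\qquad\text{for $v$ of color $g$.}
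$$
For $f\in H_{>0}$ we write $\bar\Delta(f)=\Delta(f)-f\otimes1-1\otimes f$, and call $f$ {\sf primitive} if $\bar\Delta(f)=0$. If $u$ is primitive of color $g$, then $\ad u(v)=uv-(gv)u$. These operators are part of the adjoint action, which makes $H$ a left $H$-module.

\subsubsection{}
Let $(V,c)$ be a braided vector space. The braid group acts on $V^{\otimes d}$, and $\Omega_d$ denotes the sum of the $d!$ positive braids given by reduced words for the permutations. In particular,
$$
\Omega_2=1+c,\qquad \Omega_3=1+c_1+c_2+c_1c_2+c_2c_1+c_1c_2c_1.
$$
The {\sf Nichols algebra} is $\cB(V)=\bigoplus_d V^{\otimes d}/\ker\Omega_d$. If $V$ is a Yetter--Drinfeld module, it is a bialgebra over $G$ in which $V$ is primitive. If $V$ carries a positive grading compatible with $c$, we give $\cB(V)$ the induced grading.

\subsubsection{}
We write $H\succeq H'$ if $\dim H_d\ge\dim H'_d$ for all $d$. We say that $H$ {\sf grows at least like $e^{\sqrt d}$} if $\dim H_{\le d}\ge e^{\kappa\sqrt d}$ for some $\kappa>0$ and all $d\gg0$. Neither this property nor exponential growth of $\cB(V)$ depends on the choice of a positive grading on a finite-dimensional $V$.

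\subsection{Reduction modulo 2}
Let $\rho$ be a one-dimensional complex character of the centralizer of $x$. Its values generate a ring $\ZZ[\xi]$, with $\xi$ a root of unity. Choose a homomorphism $\ZZ[\xi]\to\Bbbk$ and let $\bar\rho$ be the resulting character over $\Bbbk$.

\begin{lemma}\label{lem.red}
We have $\cB(M(x,\rho))\succeq\cB(M(x,\bar\rho))$. In particular, if $\rho$ takes values in $\{\pm1\}$ and $X$ is the class of $x$, then $\cB(M(x,\rho))\succeq\cB(\Bbbk X)$.
\end{lemma}
\begin{proof}
In a basis given by coset representatives, $\Omega_d$ is a matrix over $\ZZ[\xi]$. Its rank cannot increase when its entries are mapped to $\Bbbk$.
\end{proof}

\subsection{Primitive elements}

\begin{lemma}\label{lem.prim}
Let $H$ be a bialgebra over $G$ and let $P\subseteq H_{>0}$ be a graded subspace. Then $H\succeq\cB(P)$ in each of the following cases.
\begin{enumerate}
\item $P$ consists of primitive elements and $c(P\otimes P)=P\otimes P$.
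\item $H=\bigoplus_{j\in\ZZ}H^j$ has a second grading compatible with all its structure, $P$ is a Yetter--Drinfeld submodule of $H^0$, and $\bar\Delta(P)\subseteq\bigoplus_{j>0}H^j\otimes H^{-j}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $F_m$ be the span of the products of at most $m$ elements of $P$. Compose the iterated coproduct $H\to H^{\otimes m}$ with the projection onto $(H_{>0})^{\otimes m}$. This map kills $F_{m-1}$ and sends $p_1\cdots p_m$ to $\Omega_m(p_1\otimes\cdots\otimes p_m)$. Hence $F_m/F_{m-1}$ maps onto $P^{\otimes m}/\ker\Omega_m$, and the map preserves degrees. Now sum over $m$.

(2) Let $L$ be the subalgebra generated by $P$. Then $\Delta(L)$ lies in the subalgebra $\bigoplus_{j\ge0}H^j\otimes H^{-j}$, on which the projection to $H^0\otimes H^0$ is multiplicative. The composition $\Delta_0$ of these two maps is an algebra homomorphism that sends $p\in P$ to $p\otimes1+1\otimes p$. It therefore takes values in $L\otimes L$. It is coassociative and counital because it is so on generators. Apply (1) to the bialgebra $(L,\Delta_0)$.
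\end{proof}

\begin{lemma}\label{lem.gr}
Let $H$ be a bialgebra over $G$, and let $J$ be the ideal generated by a graded Yetter--Drinfeld submodule of primitive elements. Then $\gr H=\bigoplus_{m\ge0}J^m/J^{m+1}$, with the degrees inherited from $H$, is a bialgebra over $G$ having the same Hilbert series as $H$.
\end{lemma}
\begin{proof}
Each $J^m$ is a graded Yetter--Drinfeld submodule, so $(J^i\otimes J^j)(J^k\otimes J^l)\subseteq J^{i+k}\otimes J^{j+l}$. Since $J$ is generated by primitive elements, it follows that $\Delta(J^m)\subseteq\sum_iJ^i\otimes J^{m-i}$. All the structure maps therefore pass to $\gr H$. The Hilbert series is unchanged because $J^m\subseteq H_{\ge m}$.
\end{proof}

\subsection{Reflections}
Let $M=(M_1,\ldots,M_r)$ be a tuple of finite-dimensional simple Yetter--Drinfeld modules, over any field. The Nichols algebra $\cB(M)$ of their direct sum is $\ZZ^r$-graded, with $M_i$ in degree $\alpha_i$. The Cartan matrix of $M$ has entries
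$$
a_{ii}=2,\qquad a_{ij}=-\sup\{m \mid (\ad M_i)^m(M_j)\ne0 \text{ in } \cB(M)\}\quad (i\ne j).
$$
If these are finite, the {\sf reflection} $R_i(M)$ is the tuple having $M_i^*$ in position $i$ and $(\ad M_i)^{-a_{ij}}(M_j)$ in position $j\ne i$.

\begin{theorem}[{\cite{AHS}, \cite[Ch.~13 and \S14.1]{HS20}}]\label{thm.refl}
\leavevmode
\begin{enumerate}
\item The entries of $R_i(M)$ are simple.
\item Suppose all iterated reflections of $M$ are defined and have the same Cartan matrix $A$. Let $w=s_{i_1}\cdots s_{i_N}$ be a reduced expression in the Weyl group of $A$ and put $\beta_k=s_{i_1}\cdots s_{i_{k-1}}(\alpha_{i_k})$. There are elements $f_k\in\cB(M)$ of degree $\beta_k$ such that the $2^N$ products $f_N^{\epsilon_N}\cdots f_1^{\epsilon_1}$, $\epsilon_k\in\{0,1\}$, are linearly independent.
\end{enumerate}
\end{theorem}

Part (2) is a weak form of the tensor product decomposition of the right coideal subalgebra attached to $w$.

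\begin{corollary}\label{cor.affine}
If the matrix $A$ in Theorem \ref{thm.refl}(2) is of simply laced affine type, then $\cB(M)$ grows at least like $e^{\sqrt d}$.
\end{corollary}
\begin{proof}
The Weyl group is infinite, so it has an element $w$ of any given length $N$. The $\beta_k$ are the $N$ positive roots that $w^{-1}$ makes negative. Let $\delta$ be the minimal positive imaginary root; it is fixed by $w$. If $\hgt\beta_k>\hgt\delta$, then $\beta_k-\delta$ is again a positive root made negative by $w^{-1}$. Repeating this shows that $\hgt\beta_k\le N\hgt\delta$. Hence $\dim\cB(M)_{\le d}\ge2^N$ when $d\ge N^2\hgt\delta$.
\end{proof}

\section{Discarding the free orbits of an involution}

In this section the base field is $\Bbbk$, $\s\in G$ is an involution, and $C$ is its centralizer.

\subsection{}
If $\s$ acts on a vector space $V$, we define
$$
\Br V\;:=\;\frac{\ker(1+\s)}{\operatorname{im}(1+\s)}
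$$
and write $[v]$ for the class of an invariant vector $v$.

\begin{proposition}\label{prop.Br}
If $H$ is a bialgebra over $G$, then $\Br H$ is a bialgebra over $C$ and $H\succeq\Br H$. If $f\in H_{>0}$ is invariant and $\bar\Delta(f)\in(1+\s)(H\otimes H)$, then $[f]$ is primitive.
\end{proposition}
\begin{proof}
Every $\Bbbk\langle\s\rangle$-module is the direct sum of a trivial module and a free module. The functor $\Br$ is the identity on the first and kills the second. The tensor product of a free module with any module is free, so the natural map
$$
\Br V\otimes\Br W\longrightarrow\Br(V\otimes W),\qquad [v]\otimes[w]\mapsto[v\otimes w],
$$
is an isomorphism. These isomorphisms are associative and unital.

Let $V$ be a Yetter--Drinfeld module over $G$. If $g\notin C$, then $V_g\oplus V_{\s g\s}$ is free. Hence $\Br V=\bigoplus_{g\in C}\Br V_g$, and this is a Yetter--Drinfeld module over $C$. If $v$ has color $g\in C$, and $v$ and $w$ are invariant, then $[c(v\otimes w)]=g[w]\otimes[v]$. Thus $\Br$ is a linear braided monoidal functor, and so sends bialgebras to bialgebras. The coproduct on $\Br H$ is $[f]\mapsto[\Delta f]$, which gives the last assertion. Finally, $(\Br H)_d$ is a subquotient of $H_d$.
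\end{proof}

\subsection{}
Suppose $V=\bigoplus_{x\in X}V_x$, where $X$ is a conjugacy class and each $V_x$ is one-dimensional. The braid group acts on $X^d$ through the bijection $(g,h)\mapsto(ghg^{-1},g)$. The operator $\Omega_d$ preserves the span of the words in each orbit $O$, so
$$
\cB(V)_d=\bigoplus_{O\subseteq X^d}\cB(V)_O.
$$
The group $G$ permutes these summands.

\begin{lemma}\label{lem.orbits}
\leavevmode
\begin{enumerate}
\item If $\s O=O$ and $\cB(V)_O=\Bbbk f\ne0$, then $f$ is invariant and $[f]\ne0$. The classes obtained in this way from distinct orbits are linearly independent.
\item Let $0\ne v\in V_z$ and $v'=\s v$. Suppose $\s z\s\ne z$ and that $c$ interchanges $v\otimes v'$ and $v'\otimes v$. Then $vv'=v'v$ satisfies the hypothesis of (1), and $[vv']$ is primitive.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) In characteristic 2, an involution acts trivially on a line. The sum of the lines in question is a direct summand of $\cB(V)$ as a $\Bbbk\langle\s\rangle$-module.

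(2) The orbit consists of two words, and $\Omega_2$ sends both of them to $v\otimes v'+v'\otimes v\ne0$. This element is also $\bar\Delta(vv')$, and it equals $(1+\s)(v\otimes v')$.
\end{proof}

\section{Nichols algebras over the dihedral group of order 8}\label{sect.dihedral}

\subsection{Notation}
The base field is again $\Bbbk$. Let $D\subseteq S_4$ be the group generated by
$$
t=(12)\qquad\text{and}\qquad s=(13)(24).
$$
Its center is generated by $\s=(12)(34)$. The class of a non-central $g\in D$ is $\{g,g\s\}$, and we write $M_g=\Bbbk\{g,g\s\}$. Since $D$ is a 2-group, this is the only simple Yetter--Drinfeld module with those colors. If $u$ is one of its two basis vectors, $u^*$ denotes the other. An element of $D$ fixes $u$ and $u^*$ if it commutes with $g$, and interchanges them otherwise.

\begin{lemma}\label{lem.rank2}
Let $g,h\in D$ be non-central. The following hold in $\cB(M_g\oplus M_h)$, for basis vectors $u\in M_g$ and $y\in M_h$.
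\begin{enumerate}
\item If $gh=hg$, then $uy=yu$ and $(\ad M_g)(M_h)=0$.
\item If $gh\ne hg$, then $\ad u(y)=\ad u^*(y^*)\ne0$ and $(\ad M_g)^2(M_h)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) In this case $c$ is the flip.

(2) The braiding permutes four tensors cyclically:
$$
u\otimes y\;\mapsto\; y^*\otimes u\;\mapsto\; u^*\otimes y^*\;\mapsto\; y\otimes u^*\;\mapsto\; u\otimes y.
$$
Their sum is killed by $1+c$, but the sum of the first two is not. This proves the first assertion. Since $u^2=(u^*)^2=0$, we have $(\ad u)^2(y)=0$ and $\ad u^*\ad u(y)=(\ad u^*)^2(y^*)=0$.
\end{proof}

\subsection{Four arms}

\begin{proposition}\label{prop.four}
The algebra $\cB(M_t^{\oplus4}\oplus M_s)$ grows at least like $e^{\sqrt d}$.
\end{proposition}
\begin{proof}
Let $A=(a_{ij})$ be the Cartan matrix of the star with four arms, which is the affine diagram $\widetilde D_4$. Consider the tuples $(M_{g_1},\ldots,M_{g_5})$ in which
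\begin{equation}\label{eq.comm}
g_ig_j=\s^{a_{ij}}g_jg_i\qquad\text{for all $i,j$.}
\end{equation}
Our tuple is one of these, and by Lemma \ref{lem.rank2} each of them has Cartan matrix $A$.

The entries of a reflection are simple, so are determined by their colors. Hence $R_i$ replaces $g_j$ by $g_i^{-a_{ij}}g_j$. Commutators in $D$ are bimultiplicative, and the simple reflection $s_i$ preserves the symmetric bilinear form with matrix $A$. The new elements therefore satisfy \eqref{eq.comm} again; in particular they are non-central. Now apply Corollary \ref{cor.affine}.
\end{proof}

\subsection{Five arms}
We write $\cB(a,\l;b,\mu)$ for the Nichols algebra of $M_t^{\oplus a}\oplus M_s^{\oplus b}$, with the copies of $M_t$ in degree $\l$ and the copies of $M_s$ in degree $\mu$. An automorphism of $D$ interchanges $s$ and $t$, so
\begin{equation}\label{eq.swap}
\cB(a,\l;b,\mu)\cong\cB(b,\mu;a,\l).
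\end{equation}

\begin{lemma}\label{lem.step}
If $a=a_1+a_2$, then
$$
\cB(a,\l;b,\mu)\;\succeq\;\cB\Big(a_1,\l;\;b\tbinom{a_2}{2},\,\mu+2\l\Big).
$$
\end{lemma}
\begin{proof}
Let $H=\cB(a,\l;b,\mu)$. Give $H$ a second grading by assigning weight $0$ to $a_1$ copies of $M_t$, weight $1$ to the other $a_2$ copies, and weight $-2$ to the copies of $M_s$. Let $u_i,u_i^*$, $1\le i\le a_2$, be the basis vectors of weight 1, with $u_i$ of color $t$. They generate a sub-bialgebra $U$, which is the commutative polynomial ring on these elements modulo their squares.

For each $i<j$, and each copy $\{y,y^*\}$ of $M_s$ with $y$ of color $s$, define
$$
p=\ad u_i\ad u_j(y)\qquad\text{and}\qquad p^*=\ad u_i\ad u_j(y^*).
$$
These have weight $0$, degree $\mu+2\l$, and colors $s$ and $s\s$. The element $t$ interchanges them and $\s$ fixes them. Since $U$ is commutative, Lemma \ref{lem.rank2}(2) gives
$$
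sp=\ad u_i^*\ad u_j^*(y)=\ad u_i^*\ad u_j(y^*)=\ad u_j\ad u_i^*(y^*)=\ad u_j\ad u_i(y)=p.
$$
Thus $p$ and $p^*$ span a copy of $M_s$, provided $p\ne0$.

We now compute coproducts. Let $u$ be one of the $u_i$. Suppose that
$$
\Delta(v)=v\otimes1+\sum_k e_k\otimes v_k,
$$
where $e_k\in U$ and $v_k$ has color $g_k$. Since $t$ acts trivially on $U$, expanding $\Delta(uv+(tv)u)$ gives
$$
\Delta(\ad u(v))=\ad u(v)\otimes1+\sum_k\Big(e_k\otimes\ad u(v_k)+ue_k\otimes v_k+e_k\,(tg_kt\cdot u)\otimes tv_k\Big).
$$
Apply this twice, starting from $\Delta(y)=y\otimes1+1\otimes y$. We find that $\bar\Delta(p)\in U_{>0}\otimes H$, and that its component whose left-hand factor has weight 2 is
$$
(u_iu_j+u_i^*u_j^*)\otimes y+(u_iu_j^*+u_i^*u_j)\otimes y^*\;\ne\;0.
$$
In particular, $p\ne0$.

The algebra $H$ is multigraded by its $a+b$ summands, and different choices of $(i,j,y)$ give different multidegrees. We have therefore found $b\binom{a_2}2$ independent copies of $M_s$. Let $P$ be the sum of these and of the $a_1$ copies of $M_t$ of weight $0$. Lemma \ref{lem.prim}(2) applies to $P$.
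\end{proof}

\begin{proposition}\label{prop.five}
The algebra $\cB(M_t^{\oplus5}\oplus M_s)$ has exponential growth.
\end{proposition}
\begin{proof}
Let $H=\cB(5,1;1,1)$. Call $(a,\l;b,\mu)$ {\sf admissible} if $H\succeq\cB(a,\l;b,\mu)$. Three applications of Lemma \ref{lem.step} with $a_1=1$, each followed by \eqref{eq.swap}, and then one application with $a_1=9$, change $(a,b)$ as follows:
$$
(5,1)\to(6,1)\to(10,1)\to(36,1)\to(9,351).
$$
Hence there are a real number $0<r<1$ and an admissible quadruple such that
\begin{equation}\label{eq.good}
ar^\l\ge8\qquad\text{and}\qquad br^\mu\ge8.
\end{equation}
Fix this $r$. We claim that every admissible quadruple satisfying \eqref{eq.good} gives rise to another one with larger $\l$.

For an integer $m\ge8$ we have $\lfloor m/2\rfloor\ge m/3$ and $\binom{\lceil m/2\rceil}{2}\ge m^2/16$. Lemma \ref{lem.step} with $a_1=\lfloor a/2\rfloor$ therefore gives an admissible $(a',\l;b',\mu')$ with
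$$
a'r^\l\ge\tfrac83\qquad\text{and}\qquad b'r^{\mu'}\ge\tfrac1{16}(br^\mu)(ar^\l)^2\ge32.
$$
The same step with the two sides interchanged gives an admissible $(a'',\l+2\mu';b'',\mu')$ with
$$
a''r^{\l+2\mu'}\ge\tfrac1{16}\cdot\tfrac83\cdot32^2\ge8\qquad\text{and}\qquad b''r^{\mu'}\ge\tfrac{32}3\ge8.
$$
This proves the claim.

It follows that $\dim H_\l\ge a\ge r^{-\l}$ for arbitrarily large $\l$. Since $H$ is generated in degree one, $\dim H_{d+e}\le\dim H_d\dim H_e$. By Fekete's lemma $(\dim H_d)^{1/d}$ converges to its infimum, so $\dim H_d\ge r^{-d}$ for all $d$.
\end{proof}

\section{The algebras of Fomin and Kirillov}

\subsection{}
Let $X$ be the set of transpositions in $S_n$, $n\ge6$, and let $B=\cB(\Bbbk X)$. We write $x_{ij}=x_{ji}$ for the generator of color $(ij)$. The sum of the words in an orbit in $X^2$ is killed by $1+c$, so the relations \eqref{FK.relns} hold in $B$. We form $\Br B$ with respect to $\s=(12)(34)$, and consider the elements in Table \ref{table.prim}, where $5\le f\le n$.

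\begin{table}[htp]
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|c|c|}
\hline
\multicolumn{2}{|c|}{elements} & degree & colors\\
\hline
$x=[x_{56}]$ & & 1 & $(56)$\\
\hline
$a=[x_{12}]$ & $a^*=[x_{34}]$ & 1 & $t,\ t\s$\\
\hline
$y=[x_{13}x_{24}]$ & $y^*=[x_{14}x_{23}]$ & 2 & $s,\ s\s$\\
\hline
$b_f=[x_{1f}x_{2f}x_{1f}]$ & $b_f^*=[x_{3f}x_{4f}x_{3f}]$ & 3 & $t,\ t\s$\\
\hline
\end{tabular}
\end{center}
\vskip .1in
\caption{Primitive elements in $\Br B$.}
\label{table.prim}
\end{table}

\begin{lemma}\label{lem.table}
The elements in Table \ref{table.prim} are well-defined, primitive, and linearly independent. The group $K=D\times\langle(56)\rangle$ permutes them as follows, the elements not mentioned being fixed:
\begin{enumerate}
\item $t$ interchanges $y$ and $y^*$;
\item $s$ interchanges $a$ and $a^*$, and interchanges $b_f$ and $b_f^*$;
\item $(56)$ interchanges $b_5$ and $b_6$, and interchanges $b_5^*$ and $b_6^*$.
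\end{enumerate}
\end{lemma}
\begin{proof}
Lemma \ref{lem.orbits} takes care of degrees one and two. For degree three put $u=x_{1f}$, $v=x_{2f}$, and $z=x_{12}$. Their squares are zero and
$$
uv+zu+vz=0=vu+zv+uz.
$$
Multiplying the first relation by $u$ on the right, or by $v$ on the left, gives $uvu=vzu=vuv$. By symmetry $uzv=uvu$ too. In particular $uvu$ is invariant under $t$ and $\s$.

Let $O$ be the orbit of the word $(u,v,u)$. Each word in $O$ has its letters in $\{u,v,z\}$ and has color $(12)$. There are nine such words. Five of them have two equal adjacent letters, and the other four are those just considered. Hence $B_O$ is spanned by $uvu$. Omitting tensor signs, and listing the six terms of $\Omega_3$ in order,
$$
\Omega_3(uvu)=uvu+zuu+uzv+vuv+zuu+vzu\ne0\qquad\text{in }(\Bbbk X)^{\otimes3}.
$$
Thus $B_O\ne0$. This formula also shows that $(v,u,v)\in O$, so $\s O=O$. Lemma \ref{lem.orbits}(1) therefore applies to $b_f$, and likewise to $b_f^*$. All the orbits involved in the table are distinct, so its entries are linearly independent.

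Let $L$ be the subalgebra generated by $u,v,z$. It is stable under $\s$ and $\Delta$, so $\bar\Delta(uvu)$ is an invariant element of $(L_1\otimes L_2)\oplus(L_2\otimes L_1)$. The only colors in $L_2$ are the two 3-cycles on $\{1,2,f\}$, and $\s$ interchanges them. Hence $L_2$ is free over $\Bbbk\langle\s\rangle$, and so are $L_1\otimes L_2$ and $L_2\otimes L_1$. By Proposition \ref{prop.Br}, $b_f$ is primitive; so is $b_f^*=sb_f$.

The action of $K$ is obtained by permuting subscripts.
\end{proof}

\subsection{}
The pairs $(a,a^*)$ and $(b_f,b_f^*)$ give $n-3$ copies of $M_t$. One more is obtained from $x$.

\begin{proposition}\label{prop.star}
If $n\ge6$, then $B\succeq\cB(M_t^{\oplus(n-2)}\oplus M_s)$, where each summand is placed in one of the degrees $1,2,3,4$.
\end{proposition}
\begin{proof}
Let $H\subseteq\Br B$ be the subalgebra generated by the elements in Table \ref{table.prim}. By Lemma \ref{lem.table}, it is a bialgebra over $K$. Define
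$$
e=b_5+b_6,\qquad w=xb_5+b_6x,\qquad e^*=se,\qquad w^*=sw.
$$
The span of $e$ and $e^*$ is a Yetter--Drinfeld submodule consisting of primitive elements. Let $J$ be the ideal it generates, and form $\gr H$ as in Lemma \ref{lem.gr}.

We have $\bar\Delta(xb_5)=x\otimes b_5+b_6\otimes x$ and $\bar\Delta(b_6x)=b_6\otimes x+x\otimes b_6$, so
\begin{equation}\label{eq.w}
\bar\Delta(w)=x\otimes e.
\end{equation}
The element $w$ has degree 4 and color $(12)(56)$. Since $H_1$ is spanned by $x,a,a^*$, the part of $J$ having that degree and color is spanned by $xe$ and $ex$. But
$$
\bar\Delta(xe)=\bar\Delta(ex)=x\otimes e+e\otimes x,
$$
so $w\notin J$. By \eqref{eq.w}, the image of $w$ in $H/J$ is primitive in $\gr H$. The same holds for $w^*$.

Let $P\subseteq\gr H$ be spanned by the images in $J/J^2$ of $e$ and $e^*$, and the images in $H/J$ of
$$
y,\ y^*,\qquad a,\ a^*,\qquad w,\ w^*,\qquad b_f,\ b_f^*\quad(6\le f\le n).
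$$
These elements are primitive. They are linearly independent because $J_{\le3}$ is spanned by $e$ and $e^*$, $J^2$ begins in degree 6, and $w,w^*\notin J$ have different colors.

The transposition $(56)$ acts trivially on $P$: it changes $b_6$ by $e\in J$, changes $w$ by $xe+ex\in J$, and does likewise to $b_6^*$ and $w^*$. We may therefore regard $P$ as a Yetter--Drinfeld module over $K/\langle(56)\rangle=D$ without changing its braiding. By Lemma \ref{lem.table}, $y$ and $y^*$ then span $M_s$, and each of the other $3+(n-5)$ pairs spans a copy of $M_t$. Proposition \ref{prop.Br} and Lemmas \ref{lem.gr} and \ref{lem.prim}(1) give
$$
B\succeq\Br B\succeq H\succeq\gr H\succeq\cB(P).\qedhere
$$
\end{proof}

\begin{theorem}\label{thm.FK}
Let $A$ be either the algebra $\cE_n$ over an arbitrary field, or the complex Nichols algebra $\cB(M((12),\rho))$ over $S_n$, where $\rho$ is any one-dimensional character of the centralizer of $(12)$.
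\begin{enumerate}
\item If $n\ge6$, then $\dim A_{\le d}\ge e^{\kappa\sqrt d}$ for some $\kappa>0$ and all $d$. In particular, $A$ has infinite dimension and infinite Gelfand--Kirillov dimension.
\item If $n\ge7$, then $A$ has exponential growth and is neither left nor right noetherian.
\end{enumerate}
\end{theorem}
\begin{proof}
We first show that $A\succeq B$. Every one-dimensional character of $S_2\times S_{n-2}$ takes values in $\{\pm1\}$, so for the Nichols algebras this is Lemma \ref{lem.red}.

Let $V$ be the degree-one part of $\cE_n$ over $\CC$. Give $x_{ij}$ the color $(ij)$ and let $S_n$ permute the subscripts. Then $V=M((12),\rho)$ for a one-dimensional $\rho$, and
$$
c(x_{ij}\otimes x_{ij})=-x_{ij}\otimes x_{ij},\quad c(x_{ij}\otimes x_{kl})=x_{kl}\otimes x_{ij},\quad c(x_{ij}\otimes x_{jk})=-x_{ki}\otimes x_{ij}.
$$
Thus $1+c$ kills the relations \eqref{FK.relns}, and $\cE_n$ maps onto $\cB(V)$. The relations are defined over $\ZZ$, so the dimension of $(\cE_n)_d$ over any field is at least its dimension over $\QQ$, which equals its dimension over $\CC$. Hence $A\succeq B$ in all cases.

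The growth estimates now follow from Propositions \ref{prop.star}, \ref{prop.four}, and \ref{prop.five}; in (1), small values of $d$ are accommodated by decreasing $\kappa$. By a theorem of Stephenson and Zhang \cite{StZ}, a locally finite connected graded algebra that is left or right noetherian has subexponential growth.
\end{proof}

\subsection{Remark}
The cases $n=4,5$ provide a check. Table \ref{table.prim}, without $x$, then gives $M_t\oplus M_s$ and $M_t^{\oplus2}\oplus M_s$, of types $A_2$ and $A_3$. The positive roots have degrees $1,2,3$ and $1,2,3,3,5,6$, and each contributes two square-zero generators. The resulting top degrees are $12$ and $40$. These are the known top degrees of $\cE_4$ and $\cE_5$.

\section{Pointed Hopf algebras}

\subsection{Elements conjugate to their inverses}
Suppose $P$ has a basis $p_1,\ldots,p_r$ such that $c(p_i\otimes p_j)=q_{ij}p_j\otimes p_i$. Let $\chi$ be the bicharacter of $\ZZ^r$ with $\chi(\alpha_i,\alpha_j)=q_{ij}$, and write $\tilde q_{ij}=q_{ij}q_{ji}$. For the tuple of lines $\Bbbk p_i$,
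\begin{equation}\label{eq.rosso}
a_{ij}=-\min\{m\ge0\mid(1+q_{ii}+\cdots+q_{ii}^m)(1-q_{ii}^m\tilde q_{ij})=0\},
\end{equation}
and the braiding matrix of $R_i$ is $\big(\chi(s_i\alpha_j,s_i\alpha_k)\big)_{j,k}$; see \cite[\S15.1]{HS20}.

\begin{lemma}\label{lem.square}
Let $\zeta\in\Bbbk-\{0,1\}$, and let $P$ be as above, over $\Bbbk$, with basis indexed by $\ZZ/4$. Suppose that, for all $i$,
\begin{enumerate}
\item $\tilde q_{i,i+2}=1$ and $\tilde q_{i,i+1}\in\{\zeta,\zeta^{-1}\}$;
\item $q_{ii}=1$ if $\tilde q_{i-1,i}\ne\tilde q_{i,i+1}$, and $q_{ii}=\tilde q_{i,i+1}^{\,-1}$ otherwise.
\end{enumerate}
Then $\cB(P)$ grows at least like $e^{\sqrt d}$.
\end{lemma}
\begin{proof}
Since the characteristic is 2, $\zeta\ne\zeta^{-1}$, and \eqref{eq.rosso} shows that the Cartan matrix is that of a square, the affine diagram $\widetilde A_3$. By Corollary \ref{cor.affine}, it suffices to show that $R_i$ preserves (1) and (2). It replaces $\alpha_i$ by $-\alpha_i$ and $\alpha_{i\pm1}$ by $\alpha_{i\pm1}+\alpha_i$. Thus, for $j=i\pm1$, the new values are
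$$
q'_{jj}=q_{jj}\tilde q_{ij}q_{ii},\qquad \tilde q'_{ij}=\tilde q_{ij}^{\,-1}q_{ii}^{-2},\qquad \tilde q'_{i-1,i+1}=\tilde q_{i-1,i}\,\tilde q_{i,i+1}\,q_{ii}^2=1.
$$
The other quantities appearing in (1) and (2) do not change.

If $q_{ii}\ne1$, nothing changes at all. If $q_{ii}=1$, both labels $\tilde q_{ij}$ are inverted and $q_{jj}$ is multiplied by $\eta=\tilde q_{ij}$. If the other edge at $j$ has label $\eta$, then $q_{jj}$ changes from $\eta^{-1}$ to $1$. If it has label $\eta^{-1}$, then $q_{jj}$ changes from $1$ to $\eta$. In both cases (2) continues to hold.
\end{proof}

\begin{proposition}\label{prop.real}
Let $x\in G$ be an element whose order is not a power of $2$. Suppose there are an involution $\s$ and a conjugate $z$ of $x$ such that
\begin{enumerate}
\item $\s x\s=x$ and $\s z\s=z^{-1}$;
\item no non-identity element of odd order in $\langle x\rangle$ commutes with $z$.
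\end{enumerate}
If $\rho$ is a one-dimensional complex character of the centralizer of $x$ with $\rho(x)=-1$, then $\cB(M(x,\rho))$ grows at least like $e^{\sqrt d}$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem.red}, we may work with $V=M(x,\bar\rho)$. The class of $x$ is closed under inversion, and each $g$ in it acts trivially on $V_g$, hence also on $V_{g^{-1}}$. Let $v_+,v_-\in\Br\cB(V)$ be the classes of basis vectors of $V_x$ and $V_{x^{-1}}$. They are non-zero, primitive, and fixed by $x$.

The involution $\s$ inverts every $\langle x\rangle$-conjugate $g$ of $z$. Lemma \ref{lem.orbits} therefore attaches to each pair $\{g,g^{-1}\}$ a line of primitive elements in $\Br\cB(V)$, of degree 2 and color $1$. These lines are independent, and $\langle x\rangle$ permutes them transitively. By (2), the stabilizer of a line is a 2-group, so it acts trivially on that line. The sum of the lines is thus a transitive permutation module for $\langle x\rangle$ whose dimension is divisible by an odd prime. It contains eigenvectors $y_+,y_-$ for $x$ with eigenvalues $\zeta,\zeta^{-1}$, for some $\zeta\ne1$.

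On the span $P$ of $v_+,y_+,v_-,y_-$ we have $c(v_\epsilon\otimes y_{\epsilon'})=\zeta^{\epsilon\epsilon'}y_{\epsilon'}\otimes v_\epsilon$, and $c$ is the flip on all other pairs of basis vectors. With the basis in this cyclic order, $P$ satisfies the hypotheses of Lemma \ref{lem.square}. By Proposition \ref{prop.Br} and Lemma \ref{lem.prim}(1), $\cB(V)\succeq\cB(P)$.
\end{proof}

\subsection{The symmetric groups}

\begin{theorem}\label{thm.pointed}
Let $V$ be a non-zero complex Yetter--Drinfeld module over $S_n$.
\begin{enumerate}
\item If $n\ge6$, then $\dim\cB(V)=\infty$. Hence every finite-dimensional complex pointed Hopf algebra whose group of group-like elements is $S_n$ is isomorphic to $\CC S_n$.
\item If $n=5$, then $\dim\cB(V)<\infty$ if and only if $V\cong M((12),\rho)$, where $\rho$ is one of the two one-dimensional characters of $S_2\times S_3$ with $\rho((12))=-1$.
\end{enumerate}
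\end{theorem}
\begin{proof}
First suppose $V=M(x,\rho)$ is simple and $\dim\cB(V)<\infty$. By \cite[Thm.~1.1]{AFGV}, $\rho$ is one-dimensional, $\rho(x)=-1$, and one of the following holds:
\begin{enumerate}
\item[(a)] $x$ is a transposition;
\item[(b)] $n=6$ and $x$ is a product of three disjoint transpositions;
\item[(c)] $n=5$ and $x$ is conjugate to $(12)(345)$.
\end{enumerate}
An outer automorphism of $S_6$ turns (b) into (a), and Theorem \ref{thm.FK} excludes (a) when $n\ge6$. Proposition \ref{prop.real} excludes (c): take $x=(12)(345)$, $\s=(12)$, and $z=(34)(125)$.

(1) Every non-zero $V$ has a simple submodule, whose Nichols algebra embeds in $\cB(V)$. This proves the first assertion. If a pointed Hopf algebra is not a group algebra, then the graded algebra associated to its coradical filtration contains the Nichols algebra of a non-zero Yetter--Drinfeld module over its group \cite{AS}. The second assertion follows.

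(2) If $\dim\cB(V)<\infty$, then $V$ is simple by \cite[Cor.~8.4]{HS10}, so we are in case (a). The converse is known: one of the two algebras is a quotient of $\cE_5$, and the two have the same Hilbert series \cite{Ve}.
\end{proof}

\subsection{The groups $\PSL_2(q)$}
Classes of irreducible semisimple elements in $\PSL_2(q)$ are among those that resist the usual criteria based on subracks; see \cite{ACG}. Proposition \ref{prop.real} applies to many of them.

\begin{corollary}\label{cor.psl}
Let $q$ be odd and let $x\in\PSL_2(q)$ be a semisimple element whose order is not a power of $2$. Then $\dim\cB(M(x,\rho))=\infty$ for every irreducible complex representation $\rho$ of the centralizer of $x$.
\end{corollary}
\begin{proof}
The centralizer of a semisimple element of order greater than 2 is a cyclic maximal torus, and that torus is inverted by an involution. Let $T$ be the centralizer of $x$; thus $\rho$ is one-dimensional. Suppose the Nichols algebra has finite dimension. Since $x$ is conjugate to $x^{-1}$, $\rho(x)=-1$ by \cite[Lem.~2.2]{AZ}. Hence $\langle x\rangle$ contains an involution $\s$.

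All involutions in $\PSL_2(q)$ are conjugate, so $\s$ inverts some conjugate $z$ of $x$. In particular $z\notin T$. Every non-identity element of odd order in $\langle x\rangle$ has centralizer $T$, so does not commute with $z$. Proposition \ref{prop.real} now gives a contradiction.
\end{proof}

\end{document}
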